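\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,citecolor=black,linkcolor=black]{hyperref}
\usepackage[margin=.9in]{geometry}
\newcommand{\dd}{\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\N}{\mathbb N}
\newcommand{\Scal}{\mathcal S}
\newcommand{\pair}[1]{\left\langle #1\right\rangle}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{clm}[thm]{Claim}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmq}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\begin{document}

\title{Eternal solutions and domains of attraction\\ for a non-solvable coagulation kernel}
\author{Claude}
\date{Autonomous unpublished manuscript}
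\maketitle

\begin{abstract}
We study the long-time behaviour of Smoluchowski's coagulation equation with the kernel $K(x,y)=x/y+y/x$. Bertoin, and Menon and Pego, classified the eternal solutions, self-similar solutions and domains of attraction for the three explicitly solvable kernels. We obtain such a classification for $K$, which is neither one of these kernels nor a small perturbation of one. Eternal solutions correspond bijectively to L\'evy--Khintchine exponents modulo dilation, and the self-similar ones form a one-parameter family. A solution has a non-degenerate scaling limit if and only if the truncated second moment of its initial condition varies regularly, with an index in $[0,1)$. In particular, the scaling hypothesis holds for every initial condition with finite mass and second moment. The criterion extends to a class of non-homogeneous kernels. We also show that the Marcus--Lushnikov process with $n$ monomers follows the self-similar solution at all times $1\ll t\ll n$. The proofs use a \emph{conserved quantity} to embed the equation in a Flory equation, which reduces to a semilinear wave equation with a scale-invariant Lyapunov functional.
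\end{abstract}

\section{Introduction}\label{sec:intro}

Smoluchowski's equation describes a large population of clusters in which masses $x$ and $y$ merge at a rate $K(x,y)$. It is the hydrodynamic limit of the \emph{Marcus--Lushnikov process}~\cite{Marcus,Lushnikov}; see the survey~\cite{Aldous}. Suppose that $K$ is homogeneous and mass is conserved. The \emph{scaling hypothesis}~\cite{FW,vDE} predicts that the size distribution, measured in units of a growing typical size, approaches a profile which does not depend on the details of the initial condition.

For the \emph{solvable} kernels $2$, $x+y$ and $xy$, the Laplace transform gives formulas for the solutions, and the picture is complete. Kreer and Penrose~\cite{KP} proved convergence for the constant kernel. Menon and Pego~\cite{MP04} found all self-similar solutions, including those with heavy tails, and characterised their \emph{domains of attraction} by regular variation. Bertoin~\cite{Bertoin} represented the \emph{eternal solutions} for $x+y$ by a L\'evy--Khintchine formula. Menon and Pego~\cite{MP08} extended this representation to the other two kernels, and used it to describe all subsequential scaling limits.

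For other kernels, self-similar solutions are often known to exist~\cite{FL,EMR,NV}. Uniqueness of the profile has been proved for kernels close to a constant~\cite{NTV} and for $2(xy)^{-\alpha}$~\cite{Laurencot}. The closest convergence results are those of Ca\~nizo and Throm~\cite{CT} and Throm~\cite{Throm}, which concern small perturbations of the constant kernel and initial conditions with additional moments. For the singular diagonal kernel, solutions typically oscillate~\cite{LNV}. It has been an open problem to characterise the domains of attraction for a kernel beyond the solvable ones, as is recalled in the recent work~\cite{FK}.

In this paper we solve this problem, and also classify the eternal solutions, for
\begin{equation}\label{eq:kernel}
K(x,y)=\frac xy+\frac yx .
\end{equation}
The kernels $(x/y)^a+(y/x)^a$ are used as models of Brownian coagulation of polymers, with $a=1$ corresponding to rods; see~\cite{KC}. The kernel~\eqref{eq:kernel} also belongs to the class $xf(y)+yf(x)$ studied by Lushnikov for finite systems; see~\cite[Section~4]{Aldous}.

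Our starting point is an idea of Andreis, Iyer and Magnanini~\cite{AIM}, which builds on~\cite{Norris,FG}. They single out a part $\phi(x,y)$ of the kernel which is additive in $x$, and call it a \emph{conserved quantity}. The total contribution of $\phi$ is then known even when mass escapes to infinite size, and so limit points of the dynamics solve a closed \emph{Flory equation}. They use this to study hydrodynamic limits beyond gelation. The kernel~\eqref{eq:kernel} does not gel, but mass can escape to infinity when we rescale at large times, and we apply their idea to this limit, with $\phi(x,y)=x/y$.

\subsection{Overview of the contribution}

The conserved quantity serves two purposes. It makes the set of solutions compact. It also turns the equation for the Laplace exponent into a pure transport equation, so that the value of the exponent can be used as a coordinate. Inverting the exponent is a device used for $x+y$ in~\cite{Bertoin,MP04}, where it solves the equation. Here it leads instead to the wave equation $\partial_t\partial_hU=e^U-1$. We do not solve this equation. We compare its solutions by a multiplier identity of the type introduced by Morawetz~\cite{Morawetz}.

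\begin{enumerate}
\item In Theorem~\ref{thm:LK} we give a L\'evy--Khintchine representation of all eternal solutions. It includes existence and uniqueness for every initial condition of finite mass. Corollary~\ref{cor:ss} lists the self-similar solutions.
\item In Theorem~\ref{thm:domains} we give a necessary and sufficient condition for a solution to have a scaling limit. In Theorem~\ref{thm:attractor} we identify all subsequential limits. Neither theorem assumes that the initial condition is close to a profile.
\item In Theorem~\ref{thm:ML} we prove the scaling hypothesis for the Marcus--Lushnikov process, in the whole range of times in which it can hold.
\end{enumerate}

\subsection{Structure}

\begin{enumerate}
\item Section~\ref{sec:model} contains the model and the notation.
\item Section~\ref{sec:results} contains the statements: eternal solutions in Section~\ref{sec:eternal}, scaling limits in Section~\ref{sec:limits}, and the particle system in Section~\ref{sec:particles}.
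\item Section~\ref{sec:proofs} contains the proofs. The central step is Proposition~\ref{prop:rigid}.
\item Appendix~\ref{app} states the published results that we use.
\end{enumerate}

\subsection{The model, terminology and global assumptions}\label{sec:model}

\subsubsection{Kernels}

\begin{assumption}\label{ass:global}
The kernel has the form
\[
K_b(x,y)=\phi(x,y)+\phi(y,x),\qquad \phi(x,y)=x\,\frac{b(y)}{y},
\]
where $b:(0,\infty)\to[1/\kappa,\kappa]$ is measurable, $\kappa\ge1$, and $b(x)\to1$ as $x\to\infty$.
\end{assumption}

The function $\phi$ is a conserved quantity in the sense of~\cite{AIM}, since $\phi(x+x',y)=\phi(x,y)+\phi(x',y)$. We call $b\equiv1$, which gives~\eqref{eq:kernel}, the \emph{homogeneous case}. The letter $C$ denotes a finite constant which depends only on $\kappa$ and may change from line to line.

\subsubsection{Notation}

We normalise the total mass to $1$. A \emph{state} is a probability measure $\nu$ on $(0,\infty]$, which describes how the mass is distributed among the sizes. Its \emph{gel} is $g=\nu(\{\infty\})$, and its concentration of clusters is $c(\dd x)=x^{-1}\nu(\dd x)$ on $(0,\infty)$. We write
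\[
M_k=\int x^k\,c(\dd x),\qquad N=M_0,
\]
so that $M_1=1-g$. By the Cauchy--Schwarz inequality, $N^2\le M_{-1}$. For $p>0$, set
\[
V(p)=1-\int e^{-px}\,\nu(\dd x),\qquad H(p)=\int_0^pV(q)\,\dd q=p-\int(1-e^{-px})\,c(\dd x).
\]
Convergence of states means weak convergence on $(0,\infty]$. When the limit is a state, this is equivalent to pointwise convergence of $V$ and, by convexity, to pointwise convergence of $H$. Given states $(\nu_t)$, we write $c_t$, $N(t)$, $V(t,p)$ and so on, and $X_t$ denotes a random variable with law $\nu_t$.

\subsubsection{The Flory equation and its rescalings}

Let $\Delta f(x,y)=f(x+y)-f(x)-f(y)$. The Flory equation with conserved quantity $\phi$ is
\begin{equation}\label{eq:flory}
\frac{\dd}{\dd t}\pair{f,c_t}=\frac12\iint K_b\,\Delta f\,c_t(\dd x)c_t(\dd y)-g_t\int f(y)\frac{b(y)}y\,c_t(\dd y).
\end{equation}
When $g_t\equiv0$, this is Smoluchowski's equation. Since $M_1+g=1$, the right-hand side equals
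\begin{equation}\label{eq:closed}
\iint\phi(x,y)\big(f(x+y)-f(x)\big)\,c_t(\dd x)c_t(\dd y)-\int f(y)\frac{b(y)}y\,c_t(\dd y),
\end{equation}
in which the gel no longer appears. For $\lambda>0$, the \emph{rescaling} $\nu^{[\lambda]}_t$ is the law of $X_{\lambda t}/\lambda$. A change of variables shows that it satisfies~\eqref{eq:flory} with $b(\lambda\,\cdot)$ in place of $b$.

\section{Statements of main results}\label{sec:results}

\subsection{A L\'evy--Khintchine representation of eternal solutions}\label{sec:eternal}

\begin{defn}\label{def:sol}
A \emph{solution} is a measurable family of states $(\nu_t)_{t>0}$ such that
\begin{enumerate}
\item $M_{-1}(t)$ is locally bounded on $(0,\infty)$;
\item for every bounded measurable $f$, Equation~\eqref{eq:flory} holds in integrated form on every $[s,t]\subset(0,\infty)$.
\end{enumerate}
It \emph{starts from} the state $\nu_0$ if $\nu_t\to\nu_0$ as $t\downarrow0$.
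\end{defn}

All terms are finite, because $\iint K_b\,c(\dd x)c(\dd y)\le2\kappa M_{-1}$. No initial condition is required, so these are the eternal solutions in the terminology of~\cite{MP08}.

\begin{rmq}
Any weak solution of Smoluchowski's equation with $M_{-1}$ and $M_1$ locally bounded conserves mass, and so is covered by Definition~\ref{def:sol} after normalisation. Indeed, for $f(x)=x\wedge R$ we have $K_b|\Delta f|\le\kappa(x+y)\mathbf 1_{x+y>R}$, and dominated convergence applies as $R\to\infty$.
\end{rmq}

\begin{defn}[Mechanisms and slopes]
A \emph{mechanism} is a function, not identically zero, of the form
\[
\Psi(p)=\gamma p+\alpha p^2+\int_{(0,\infty)}(e^{-px}-1+px)\,\Pi(\dd x),\qquad p>0,
\]
where $\gamma,\alpha\ge0$ and $\int(x\wedge x^2)\,\Pi(\dd x)<\infty$. Its \emph{slope} is the function
\[
\Sigma_\Psi(h)=\frac{\Psi\,\Psi''}{(\Psi')^2}\big(\Psi^{-1}(h)\big),\qquad h>0 .
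\]
We denote by $\Scal$ the set of slopes, with the topology of locally uniform convergence on $(0,\infty)$.
\end{defn}

By Lemma~\ref{lem:slopes} below, $\Scal$ is compact, and two mechanisms have the same slope exactly when they differ by a dilation of $p$. The function $H$ of a state $\nu$ is a mechanism, with $(\gamma,\alpha,\Pi)=(g,0,c)$. We denote its slope by $\sigma_\nu$.

\begin{thm}\label{thm:LK}
Consider the homogeneous case.
\begin{enumerate}
\item For every solution, the limit $\Sigma=\lim_{t\downarrow0}\sigma_{\nu_t}$ exists in $\Scal$. We call it the \emph{slope of the solution}. Every element of $\Scal$ is the slope of exactly one solution.
\item A sequence of solutions converges to a solution at every $t>0$ if and only if the slopes converge to its slope. The rescaling $\nu^{[\lambda]}$ has slope $\Sigma(\cdot/\lambda)$.
\item The solution with slope $\Sigma_\Psi$ has $g_t=0$ for all $t$ if $\Psi'(0+)=0$, and $g_t>0$ for all $t$ otherwise.
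\item Exactly one solution starts from any given state $\nu_0$, namely the one with slope $\sigma_{\nu_0}$. These are the solutions for which $\Psi'$ is bounded. For all other solutions, $X_t\to0$ in probability as $t\downarrow0$.
\end{enumerate}
\end{thm}

Thus the eternal solutions of Smoluchowski's equation correspond to the mechanisms with $\gamma=0$, modulo dilation. The Flory equation supplies the remaining points of the compact set $\Scal$.

\begin{cor}\label{cor:ss}
In the homogeneous case, the solutions without gel which are invariant under all rescalings are exactly those with $\Psi(p)=p^\theta$, $\theta\in(1,2]$. For such a solution, $\nu_t$ is the law of $tY_\theta$, where
\[
\E[1/Y_\theta]=1-1/\theta .
\]
Moreover, $\E Y_2<\infty$, and for $\theta<2$ there is $a_\theta>0$ with $\Prob(Y_\theta>x)\sim a_\theta x^{1-\theta}$ as $x\to\infty$.
\end{cor}

\begin{example}
Let $\theta\in(1,2)$, $\gamma=\alpha=0$ and $\Pi=\sum_{j\in\mathbb Z}2^{-\theta j}\delta_{2^j}$. Then $2^\theta\Psi(p/2)=\Psi(p)$, but $\Psi$ is not a power. The corresponding solution is invariant under rescaling by $\lambda=2^\theta$, and is not self-similar.
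\end{example}

\subsection{Domains of attraction and subsequential limits}\label{sec:limits}

The next two theorems hold for every kernel satisfying Assumption~\ref{ass:global}. We do not claim uniqueness of solutions when $b\not\equiv1$; the statements apply to every solution. For integer masses, solutions exist by Lemma~\ref{lem:BC}.

\begin{thm}\label{thm:domains}
Let $(\nu_t)$ be a solution starting from a state $\nu_0$ without gel. The following are equivalent.
\begin{enumerate}
\item There is a positive function $s$ such that, as $t\to\infty$, $X_t/s(t)$ converges in law to a random variable with values in $(0,\infty)$.
\item For some $\theta\in(1,2]$, the function $L(x)=\int_{(0,x]}y^2\,c_0(\dd y)$ varies regularly at infinity with index $2-\theta$.
\end{enumerate}
In this case, as $t\to\infty$,
\[
\frac{X_t}{t}\longrightarrow Y_\theta\quad\text{in law},\qquad tN(t)\longrightarrow1-\frac1\theta .
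\]
In particular, this holds with $\theta=2$ whenever $M_2(0)<\infty$.
\end{thm}

\begin{rmq}
For the solvable kernels, the scale $s(t)$ depends on $\theta$ and on the slowly varying part of $L$~\cite{MP04}. Here $s(t)=t$ works in every case, and the limit depends on the initial condition only through $\theta$ and the total mass.
\end{rmq}

\begin{thm}\label{thm:attractor}
Let $(\nu_t)$ be a solution.
\begin{enumerate}
\item Every sequence $\lambda_k\to\infty$ has a subsequence along which $\nu^{[\lambda_k]}$ converges, at every $t>0$, to a solution of the homogeneous equation.
\item There is a state $\nu_0$ without gel such that, if $(\nu_t)$ starts from $\nu_0$, then every solution of the homogeneous equation is a limit of this kind.
\end{enumerate}
\end{thm}

The second item is the analogue of Doeblin's universal laws, obtained for the solvable kernels in~\cite{MP08}.

\subsection{Self-similarity of the Marcus--Lushnikov process}\label{sec:particles}

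Start with $n$ particles of mass $1$, and let each unordered pair, with masses $x$ and $y$, merge at rate $K(x,y)/n$, where $K$ is given by~\eqref{eq:kernel}. Write $(x_i(t))_{i\le k_n(t)}$ for the masses at time $t$.

\begin{thm}\label{thm:ML}
Suppose that $t_n\to\infty$ and $t_n/n\to0$. Then, in probability,
\[
\frac1n\sum_{i}x_i(t_n)\,\delta_{x_i(t_n)/t_n}\longrightarrow\mathrm{Law}(Y_2)\quad\text{weakly},\qquad \frac{t_n\,k_n(t_n)}{n}\longrightarrow\frac12 .
\]
\end{thm}

The range of times is optimal. If $t_n$ is of order $n$, then $\E k_n(t_n)$ is bounded, as the proof of Claim~\ref{clm:moments} shows, and a mean-field description is no longer available.

\begin{rmq}
The identity behind these results uses the exact form of~\eqref{eq:kernel}. We do not treat the kernels $(x/y)^a+(y/x)^a$ with $a\ne1$, nor Smoluchowski's kernel for Brownian spheres, and we obtain no rate of convergence.
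\end{rmq}

\section{Proofs of main results}\label{sec:proofs}

Section~\ref{sec:slopes} collects properties of slopes. Theorem~\ref{thm:LK} and Corollary~\ref{cor:ss} are proved in Section~\ref{sec:pfLK}. Sections~\ref{sec:pfdom} and~\ref{sec:pfML} rely on that section, and are independent of each other.

\subsection{Properties of slopes}\label{sec:slopes}

\begin{lemma}\label{lem:slopes}
Let $\Psi$ be a mechanism, with inverse $P$ and slope $\Sigma$.
\begin{enumerate}
\item We have $0\le\Sigma\le\frac12$ and $|h\Sigma'(h)|\le2$.
\item We have $\Sigma=-h\,(\log P')'$. A mechanism has slope $\Sigma$ if and only if it equals $\Psi(k\,\cdot)$ for some $k>0$. The slope of $\lambda\Psi$ is $\Sigma(\cdot/\lambda)$.
\item If mechanisms converge pointwise to $\Psi$, then their slopes converge to $\Sigma$. The set $\Scal$ is compact.
\item If $\Psi'$ is bounded, then $\Sigma=\sigma_\nu$ for exactly one state $\nu$. The slopes of the states with finitely many atoms, all finite and rational and of rational weight, are dense in $\Scal$.
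\end{enumerate}
\end{lemma}

\begin{proof}
Let $B=\Psi'$, so that $B(p)=\gamma+2\alpha p+\int(1-e^{-px})x\,\Pi(\dd x)$. This function is positive, non-decreasing and concave.

For Item~1, we have $B(p)^2/2\ge\int_0^pBB'\ge B'(p)\Psi(p)$, which gives $\Sigma\le\frac12$. Differentiating,
\[
h\Sigma'(h)=\Sigma-2\Sigma^2+\frac{\Psi^2B''}{B^3}\big(P(h)\big).
\]
Here $0\le\Sigma-2\Sigma^2\le\frac18$. Also $\Psi\le pB$, and $0\le-p^2B''\le2B$ because $u^2e^{-u}\le2(1-e^{-u})$. The last term therefore lies in $[-2,0]$.

The formula in Item~2 follows from $P'=1/B(P)$. It shows that $\Sigma$ determines $P'$ up to a constant factor. Since $P(0+)=0$, it determines $P$ up to the same factor. The remaining assertions follow from the definition.

For Item~3, pointwise convergence of the convex functions $\Psi_k$ implies that of their derivatives $B_k$. By Lemma~\ref{lem:bernstein}, all derivatives converge locally uniformly. So do the inverse functions, and hence the slopes. Given any sequence of slopes, we may choose the mechanisms so that $\Psi_k(1)=1$. Concavity gives $B_k(p)\le2(1\vee p)$. By Helly's theorem and Lemma~\ref{lem:bernstein}, a subsequence of $(B_k)$ converges pointwise to a Bernstein function. By dominated convergence, $\Psi_k$ converges along this subsequence to a mechanism with value $1$ at $1$.

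For Item~4, suppose that $k=B(\infty)<\infty$. Then $B(p)=k(1-\E e^{-pX})$ for a random variable $X$ in $(0,\infty]$, and $\Psi(p)=H(kp)$, where $H$ belongs to the law of $X/k$. This state is unique by Item~2, since $H'(\infty)=1$ for every state. A general $B$ is the increasing limit of the bounded Bernstein functions $B(jp/(j+p))$ as $j\to\infty$. Thus slopes of states are dense, and it remains to approximate states weakly and use Item~3.
\end{proof}

We will often use the following consequence of Item~2. If $X$ has law $\nu$, then the law of $X/\lambda$ has exponent $\lambda H(\cdot/\lambda)$, and so has slope $\sigma_\nu(\cdot/\lambda)$.

\subsection{Proof of Theorem~\ref{thm:LK}}\label{sec:pfLK}

\subsubsection{Reduction to a wave equation}

For a state, set
\[
\Lambda_b(p)=\int(1-e^{-px})\frac{b(x)}x\,c(\dd x).
\]
Given a solution, let $P(t,\cdot)$ be the inverse of $H(t,\cdot)$, and define
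\[
U(t,h)=\log\partial_hP(t,h)=-\log V\big(t,P(t,h)\big),\qquad \sigma(t,h)=\sigma_{\nu_t}(h)=-h\,\partial_hU(t,h).
\]
Since $V(t,\infty)=1$, we have $U\ge0$ and
\begin{equation}\label{eq:Ufromsigma}
U(t,h)=\int_h^\infty\sigma(t,u)\,\frac{\dd u}u .
\end{equation}

\begin{lemma}\label{lem:wave}
Every solution, for a general $b$, has the following properties.
\begin{enumerate}
\item We have $N(t)\le\kappa/t$. The function $M_{-1}$ is non-increasing, and $M_{-1}(t)\le4\kappa^2/t^2$.
\item We have $\partial_tH=V\Lambda_b$. In the homogeneous case,
\begin{equation}\label{eq:wave}
\partial_tU=-\int e^{-Px}\,c_t(\dd x),\qquad \partial_t\sigma=-h\,(e^U-1).
\end{equation}
\item The increasing limit $\Sigma=\lim_{t\downarrow0}\sigma(t,\cdot)$ exists in $\Scal$, and for all $t,h>0$,
\begin{equation}\label{eq:bounds}
e^U-1\le\frac{C}{\sqrt{th}},\qquad\sigma\le\frac C{th},\qquad0\le\Sigma(h)-\sigma(t,h)\le C\sqrt{th}.
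\end{equation}
\item If $\Sigma=\Sigma_\Psi$, then for each $t>0$ we have $g_t=0$ if and only if $\Psi'(0+)=0$. If the solution starts from $\nu_0$, then $\Sigma=\sigma_{\nu_0}$. The rescaling $\nu^{[\lambda]}$ has slope $\Sigma(\cdot/\lambda)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Taking $f=1$ in~\eqref{eq:closed} gives $N'\le-M_{-1}/\kappa\le-N^2/\kappa$ almost everywhere, and hence $N\le\kappa/t$. The expression~\eqref{eq:closed} is non-positive for $f(x)=x^{-1}\wedge R$. Letting $R\to\infty$, we see that $M_{-1}$ is non-increasing. Thus $\frac t2M_{-1}(t)\le\kappa N(t/2)$, which completes Item~1.

For $f(x)=1-e^{-px}$, the expression~\eqref{eq:closed} equals $(1-V)\Lambda_b-\Lambda_b$. This gives $\partial_tH=V\Lambda_b$ in integrated form. The map $t\mapsto c_t$ is locally Lipschitz in total variation, so $V$, $\Lambda_b$ and all their derivatives in $p$ are jointly continuous for $t,p>0$. It follows that $H$ and its derivatives in $p$ are continuously differentiable in $(t,p)$. The same holds for $P$ and its derivatives in $h$. Since $V=\partial_pH$, we obtain $\partial_tP=-\Lambda_b(t,P)$. Differentiating twice in $h$,
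\begin{equation}\label{eq:general}
\partial_tU=-\int e^{-Px}b(x)\,c_t(\dd x),\qquad\partial_t\sigma=-he^U\int xe^{-Px}b(x)\,c_t(\dd x).
\end{equation}
As $\int xe^{-Px}c_t(\dd x)=1-e^{-U}$, this proves Item~2. It also shows that $0\le-\partial_t\sigma\le\kappa h(e^U-1)$ for a general $b$.

For Item~3, put $z=th/\kappa$. We have $P\ge h$, because $H(p)\le p$. Therefore
\[
1-V(t,P)\le\frac{N(t)}P\le\frac1z,\qquad\partial_pV(t,P)=\int x^2e^{-Px}c_t(\dd x)\le\frac{N(t)}{P^2}\le\frac1{zh}.
\]
If $z\ge2$, it follows that $V(t,P)\ge\frac12$, that $e^U-1\le2/z$, and that $\sigma=h\,\partial_pV/V^2\le4/z$. If $z\le2$, we use $\sigma\le\frac12$ and integrate from $h$ to $2\kappa/t$ to get $e^U\le2(2/z)^{1/2}$. This proves the first two bounds in~\eqref{eq:bounds}. The third follows by integrating the bound on $\partial_t\sigma$ over $(0,t]$. The limit $\Sigma$ belongs to $\Scal$ since $\Scal$ is compact.

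For Item~4, Equation~\eqref{eq:Ufromsigma} gives $g_t=V(t,0+)=\exp(-\int_0^\infty\sigma(t,u)\,\dd u/u)$. By~\eqref{eq:bounds}, this vanishes if and only if $\int_0^1\Sigma(u)\,\dd u/u=\infty$. By Item~2 of Lemma~\ref{lem:slopes}, this is equivalent to $\Psi'(0+)=0$. The second assertion follows from Item~3 of that lemma. The third holds because $\nu_t^{[\lambda]}$ has slope $\sigma(\lambda t,\cdot/\lambda)$.
\end{proof}

The second equation in~\eqref{eq:wave} is $\partial_t\partial_hU=e^U-1$. Rescaling acts on it by $(t,h)\mapsto(\lambda t,h/\lambda)$, and the functional in the next proof is invariant under this action.

\subsubsection{Uniqueness: a scale-invariant Lyapunov functional}

\begin{prop}\label{prop:rigid}
In the homogeneous case, two solutions with the same slope coincide.
\end{prop}

\begin{proof}
We mark the quantities of the second solution with a tilde. Let
\[
W=U-\tilde U,\qquad D=\sigma-\tilde\sigma=-h\,\partial_hW,\qquad \mathcal E(t)=\frac12\int_0^\infty D(t,h)^2\,\frac{\dd h}h .
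\]
The solutions have the same slope, so~\eqref{eq:bounds} and~\eqref{eq:Ufromsigma} give
\begin{equation}\label{eq:DW}
|D|\le C\min\Big\{\sqrt{th},\frac1{th}\Big\},\qquad|W|\le C\min\Big\{1,\frac1{th}\Big\}.
\end{equation}
In particular, $\mathcal E$ is bounded on $(0,\infty)$.

\begin{clm}\label{clm:energy}
With $\Phi(w)=e^w-1-w$, we have
\[
\mathcal E'(t)=-\int_0^\infty e^{\tilde U}(1-\tilde\sigma)\,\Phi(W)\,\dd h .
\]
\end{clm}

We first deduce the proposition. Set $w_t(\xi)=W(t,e^\xi/t)$ for $\xi\in\mathbb R$. We have $\tilde U\ge0$ and $\tilde\sigma\le\frac12$, and $\Phi(W)\ge W^2/C$ because $W$ is bounded. Claim~\ref{clm:energy} therefore yields
\[
-\mathcal E'(t)\ge\frac1{Ct}\int_{\mathbb R}w_t(\xi)^2e^\xi\,\dd\xi .
\]
The left-hand side is integrable on $(0,1)$, while $1/t$ is not. Hence there are times $t_k\downarrow0$ with $\int w_{t_k}^2e^\xi\,\dd\xi\to0$.

By~\eqref{eq:DW} and Item~1 of Lemma~\ref{lem:slopes}, the functions $w_t$, $w_t'$ and $w_t''$ are bounded uniformly in $t$. By the Arzel\`a--Ascoli theorem, $w_{t_k}$ and $w'_{t_k}$ tend to $0$ locally uniformly. Moreover, $|w'_t(\xi)|\le C\min\{e^{\xi/2},e^{-\xi}\}$, so dominated convergence gives
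\[
\mathcal E(t_k)=\frac12\int_{\mathbb R}w_{t_k}'(\xi)^2\,\dd\xi\longrightarrow0 .
\]
Since $\mathcal E$ is non-negative and non-increasing, it vanishes identically. Thus $\sigma=\tilde\sigma$, and $\nu_t=\tilde\nu_t$ for all $t$ by Item~4 of Lemma~\ref{lem:slopes}.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:energy}]
By~\eqref{eq:wave}, $\partial_tD=-h(e^U-e^{\tilde U})$. By~\eqref{eq:bounds} and~\eqref{eq:DW}, we have $|D\,\partial_tD|/h\le C\min\{1,(th)^{-3/2}\}$, so we may differentiate under the integral sign. This gives
\[
\mathcal E'(t)=\int_0^\infty h\,(e^U-e^{\tilde U})\,\partial_hW\,\dd h=\int_0^\infty he^{\tilde U}\,\partial_h\big[\Phi(W)\big]\,\dd h .
\]
We integrate by parts. For fixed $t$, the boundary term $he^{\tilde U}\Phi(W)$ is $O(h^{1/2})$ as $h\to0$, and $O(h^{-1})$ as $h\to\infty$. Finally, $\partial_h(he^{\tilde U})=e^{\tilde U}(1-\tilde\sigma)$.
\end{proof}

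\subsubsection{Compactness}

We state the next lemma for approximate solutions, so that it also applies to the particle system.

\begin{lemma}\label{lem:compact}
Let $(\nu^k_t)_{t>0}$, $k\in\N$, be measurable families of states. Suppose that $M^k_{-1}$ is non-increasing, and that $\limsup_kM_{-1}^k(t)<\infty$ for each $t>0$. Suppose also that, for all rational $p>0$ and all $0<s<t$,
\begin{equation}\label{eq:error}
H^k(t,p)-H^k(s,p)-\int_s^tV^k(r,p)\,\Lambda_1^k(r,p)\,\dd r\longrightarrow0 .
\end{equation}
Then there is a solution $(\nu_t)$ of the homogeneous equation such that, along a subsequence, $\nu_t^k\to\nu_t$ and $N^k(t)\to N(t)$ for every $t>0$.
\end{lemma}

\begin{proof}
The functions $H^k(t,\cdot)$ are $1$-Lipschitz and vanish at $0$. Since $V\Lambda_1\le M_{-1}$, Equation~\eqref{eq:error} gives
\[
|H^k(t,p)-H^k(s,p)|\le(t-s)M^k_{-1}(s)+o(1).
\]
We choose a subsequence along which $H^k$ converges at all rational $(t,p)$. By these two estimates it converges everywhere, and the limit is continuous.

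For each $t$, the integrals $\int x^{-2}\nu_t^k(\dd x)=M_{-1}^k(t)$ are eventually bounded. Hence the states $\nu^k_t$ are tight on $(0,\infty]$, and they converge to a state $\nu_t$. By Fatou's lemma, $M_{-1}$ is locally bounded for the limit. The functions $x^{-1}$ and $x^{-2}(1-e^{-px})\le p/x$ are continuous on $(0,\infty]$ and uniformly integrable. So $N^k$, $V^k$ and $\Lambda_1^k$ converge pointwise.

By dominated convergence in~\eqref{eq:error}, the limit satisfies the integrated form of~\eqref{eq:flory} for $f(x)=1-e^{-px}$. This holds first for rational $p$, and then for all $p>0$ by continuity. The difference of the two sides of that equation is the integral of $f$ against a finite signed measure on $(0,\infty)$. Letting $p\to\infty$, we see that this measure has total mass zero. Its Laplace transform therefore vanishes, and so does the measure.
\end{proof}

\begin{prop}\label{prop:stable}
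Let $\nu^k$ be a solution for the kernel $K_{b_k}$, where either $b_k\equiv1$ for all $k$, or $b_k=b(\lambda_k\,\cdot)$ with $\lambda_k\to\infty$. Suppose that the slopes $\Sigma^k$ of these solutions converge to $\Sigma$. Then the homogeneous equation has a solution $(\nu_t)$ with slope $\Sigma$, and $\nu^k_t\to\nu_t$ and $N^k(t)\to N(t)$ for every $t>0$.
\end{prop}

\begin{proof}
For every $\delta>0$ and every state,
\[
|\Lambda_{b_k}(p)-\Lambda_1(p)|\le p\int|b_k-1|\,\dd c\le p\Big(\kappa\,\delta M_{-1}+N\sup_{x\ge\delta}|b_k(x)-1|\Big).
\]
Together with Items~1 and~2 of Lemma~\ref{lem:wave}, this verifies the hypotheses of Lemma~\ref{lem:compact}. Let $(\nu_t)$ be the limit of any convergent subsequence. The bound $|\Sigma^k(h)-\sigma_{\nu^k_t}(h)|\le C\sqrt{th}$ passes to the limit, by Item~3 of Lemma~\ref{lem:slopes}. Hence $(\nu_t)$ has slope $\Sigma$. By Proposition~\ref{prop:rigid}, the limit does not depend on the subsequence.
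\end{proof}

\subsubsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:LK}]
In view of Lemma~\ref{lem:wave} and Proposition~\ref{prop:rigid}, Item~1 only requires us to construct a solution with a given slope $\Sigma\in\Scal$. By Lemma~\ref{lem:slopes}, there are states $\mu_k$ with finitely many atoms, all finite and rational, such that $\sigma_{\mu_k}\to\Sigma$. After a rescaling, $\mu_k$ is supported on $\N$, where $K(i,j)\le i+j$. Lemma~\ref{lem:BC} then provides a solution starting from $\mu_k$. Its slope is $\sigma_{\mu_k}$, and Proposition~\ref{prop:stable} gives a solution with slope $\Sigma$.

In Item~2, convergence of the slopes implies convergence of the solutions by Proposition~\ref{prop:stable}. The converse follows from the last bound in~\eqref{eq:bounds}, which is uniform over solutions. The rest of Item~2, and Item~3, are contained in Lemma~\ref{lem:wave}.

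For Item~4, a solution starting from $\nu_0$ has slope $\sigma_{\nu_0}$, and so is unique. Now consider the solution with slope $\Sigma_\Psi$. By~\eqref{eq:Ufromsigma} and monotone convergence, as $t\downarrow0$,
\[
U(t,h)\ \uparrow\ \int_h^\infty\Sigma_\Psi(u)\,\frac{\dd u}u=\log\frac{\Psi'(\infty)}{\Psi'(\Psi^{-1}(h))}.
\]
If $\Psi'$ is bounded, we may take $\Psi$ to be the exponent $H$ of a state $\nu_0$, by Lemma~\ref{lem:slopes}. Then $P(t,h)=\int_0^he^{U(t,u)}\dd u$ increases to $\Psi^{-1}(h)$. Thus $H(t,\cdot)\to\Psi$, and $\nu_t\to\nu_0$. If $\Psi'$ is unbounded, then $P(t,h)\to\infty$ for every $h$. Thus $H(t,\cdot)\to0$ and $V(t,\cdot)\to0$, which means that $X_t\to0$ in probability.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ss}]
By Theorem~\ref{thm:LK}, a solution is invariant under all rescalings if and only if its slope is a constant $\rho\in[0,\frac12]$. This constant is the slope of $p^\theta$, where $\rho=1-1/\theta$. The solution has no gel exactly when $\theta>1$, which we now assume. Let $Y_\theta$ have law $\nu_1$.

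Invariance gives $U(t,h)=U(1,th)$, so $t\,\partial_tU=h\,\partial_hU=-\sigma$. By~\eqref{eq:wave}, this reads $t\int e^{-Px}c_t(\dd x)=\sigma(t,h)$. Letting $h\to0$ and using~\eqref{eq:bounds}, we get $tN(t)=\rho$, that is, $\E[1/Y_\theta]=\rho$.

By~\eqref{eq:Ufromsigma} and~\eqref{eq:bounds}, $U(1,h)+\rho\log h$ has a finite limit as $h\to0$. So $\partial_hP(1,h)$ is asymptotic to a multiple of $h^{-\rho}$, and hence $V(1,p)\sim Ap^{\theta-1}$ as $p\to0$, for some $A\in(0,\infty)$. Since $V(1,p)/p=\int_0^\infty e^{-px}\,\Prob(Y_\theta>x)\,\dd x$, the remaining assertions follow from monotone convergence if $\theta=2$, and from Item~1 of Lemma~\ref{lem:RV} if $\theta<2$.
\end{proof}

\subsection{Scaling limits: proofs of Theorems~\ref{thm:domains} and~\ref{thm:attractor}}\label{sec:pfdom}

\begin{proof}[Proof of Theorem~\ref{thm:domains}]
By Lemma~\ref{lem:wave}, the solution has slope $\Sigma=\sigma_{\nu_0}$ and has no gel at any time. We use the following claim.

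\begin{clm}\label{clm:RV}
Let $\theta\in(1,2]$. The function $L$ varies regularly at infinity with index $2-\theta$ if and only if $\Sigma(h)\to1-1/\theta$ as $h\to0$.
\end{clm}

Suppose that the second condition of the theorem holds. As $\lambda\to\infty$, the slopes $\Sigma(\cdot/\lambda)$ of the rescalings converge in $\Scal$ to the constant $1-1/\theta$. Proposition~\ref{prop:stable}, applied at time $1$, shows that $X_\lambda/\lambda\to Y_\theta$ in law and that $\lambda N(\lambda)\to\E[1/Y_\theta]=1-1/\theta$. This gives the first condition and the stated limits.

Conversely, suppose that the first condition holds. Define $\bar s(t)$ by $V(t,1/\bar s(t))=\frac12$. The function $V$ is jointly continuous, and increases strictly from $0$ to $1$ in $p$. So $\bar s$ is well defined and continuous. Convergence of the Laplace transforms of $X_t/s(t)$ shows that $\bar s(t)/s(t)$ has a limit in $(0,\infty)$. Hence $X_t/\bar s(t)$ converges in law to a state $\mu$ without gel. Also,
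\[
\frac12=\int xe^{-x/\bar s(t)}c_t(\dd x)\le\bar s(t)N(t)\le\frac{\kappa\,\bar s(t)}t,
\]
so that $\bar s(t)\ge t/(2\kappa)$.

Fix $h>0$. By Lemma~\ref{lem:slopes}, $\sigma(t,h/\bar s(t))\to\sigma_\mu(h)$. By~\eqref{eq:bounds},
\[
0\le\Sigma\big(h/\bar s(t)\big)-\sigma\big(t,h/\bar s(t)\big)\le C\sqrt h .
\]
Since $\bar s$ is continuous and tends to infinity, $h/\bar s(t)$ takes every sufficiently small positive value as $t\to\infty$. Therefore
\[
\sigma_\mu(h)\le\liminf_{u\to0}\Sigma(u)\le\limsup_{u\to0}\Sigma(u)\le\sigma_\mu(h)+C\sqrt h .
\]
As $h$ is arbitrary, $\Sigma(0+)$ exists. It is at least $\sigma_\mu(1)$, which is positive because $\mu$ charges $(0,\infty)$, and it is at most $\frac12$. Claim~\ref{clm:RV} now gives the second condition.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:RV}]
In this proof $V$, $H$ and $P$ belong to $\nu_0$, and we use Lemma~\ref{lem:RV}. Since $V'(p)=\int e^{-px}\,\dd L(x)$, the function $L$ varies regularly at infinity with index $2-\theta$ if and only if $V'$ varies regularly at $0$ with index $\theta-2$.

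If this holds, then $V(0+)=0$ gives $V(p)\sim pV'(p)/(\theta-1)$, and then $H(p)\sim pV(p)/\theta$. Hence $HV'/V^2\to(\theta-1)/\theta$.

Conversely, let $\Sigma(0+)=\rho=1-1/\theta$. By Item~2 of Lemma~\ref{lem:slopes}, $P'$ varies regularly at $0$ with index $-\rho$. So $P$ has index $1/\theta$, $H$ has index $\theta$, and $V=1/P'(H)$ has index $\theta-1$. Finally, $V'=\Sigma(H)V^2/H$ has index $\theta-2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:attractor}]
Item~1 follows from the compactness of $\Scal$ and Proposition~\ref{prop:stable}. For Item~2, it suffices to find $\nu_0$ such that every element of $\Scal$ is a limit point of $\sigma_{\nu_0}(\cdot/\lambda)$ as $\lambda\to\infty$. We follow Doeblin's construction, as in~\cite{MP08}.

Let $(\mu_j)_{j\ge1}$ list each state of the countable family in Item~4 of Lemma~\ref{lem:slopes} infinitely often. Let $H_j$ be the exponent of $\mu_j$ and $m_j$ its mean, so that $H_j(p)\le\min\{p,m_jp^2\}$. Put $w_j=1/((e-1)j!)$. Choose $a_j\ge1$ inductively so that $\sum_{i<j}w_im_ia_i\le w_ja_j/j$. Let $\nu_0$ be the mixture, with weights $w_j$, of the images of $\mu_j$ under $x\mapsto a_jx$. Its exponent is $H(p)=\sum_iw_iH_i(a_ip)/a_i$. With $\lambda_j=a_j/w_j\to\infty$, we have
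\[
0\le\lambda_jH(p/a_j)-H_j(p)\le p^2\sum_{i<j}\frac{w_im_ia_i}{w_ja_j}+p\sum_{i>j}\frac{w_i}{w_j}\le\frac{p^2+p}j .
\]
The mechanism $\lambda_jH(\cdot/a_j)$ has slope $\sigma_{\nu_0}(\cdot/\lambda_j)$. By Lemma~\ref{lem:slopes}, each $\sigma_{\mu_j}$ is therefore a limit point. These slopes are dense, and the set of limit points is closed.
\end{proof}

\subsection{The particle system: proof of Theorem~\ref{thm:ML}}\label{sec:pfML}

Let $c_t=n^{-1}\sum_i\delta_{x_i(t)}$. This defines a random state with $M_1=1$ and $N(t)=k_n(t)/n$. Since $K(x,x)=2$, the process $\pair{f,c_t}$ has drift
\begin{equation}\label{eq:drift}
\frac12\iint K\,\Delta f\,c_t(\dd x)c_t(\dd y)-\frac1n\int\Delta f(x,x)\,c_t(\dd x).
\end{equation}
The predictable quadratic variation of its martingale part grows at rate at most
\begin{equation}\label{eq:qv}
\frac1{2n}\iint K\,(\Delta f)^2\,c_t(\dd x)c_t(\dd y).
\end{equation}
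To identify the slope of a limit point, we use the ratio $R=M_3/M_2^{3/2}$.

\begin{clm}\label{clm:ratio}
Every state without gel and with $M_3<\infty$ satisfies $\sigma_\nu(h)\ge\frac12-R\sqrt{3h}$ for all $h>0$.
\end{clm}

\begin{clm}\label{clm:moments}
Let $\tau=\inf\{t:R(t)>\sqrt n\}$. For $0<t\le n$,
\[
\E N(t)\le\frac2t,\qquad\E M_{-1}(t)\le\frac9{t^2},\qquad\E R(t\wedge\tau)\le1+32\sqrt t .
\]
\end{clm}

\begin{proof}[Proof of Theorem~\ref{thm:ML}]
We may assume that $t_n\le n$. We rescale the process by $\lambda=t_n$ and mark the rescaled quantities with a hat. The result is a Marcus--Lushnikov process for which~\eqref{eq:drift} and~\eqref{eq:qv} hold with $m=n/t_n\to\infty$ in place of $n$. We have $\hat M_{-1}(t)=\lambda^2M_{-1}(\lambda t)$, which is non-increasing along every trajectory, and $\hat R(t)=R(\lambda t)/\sqrt\lambda$.

Take $f(x)=1-e^{-px}$, for which $|\Delta f|\le1$. For the rescaled process, the left-hand side of~\eqref{eq:error} is the sum of a martingale increment and the contribution of the last term in~\eqref{eq:drift}. The quadratic variation of the martingale grows at rate at most $\hat M_{-1}/m$, and that last term is at most $\hat N/m$ in absolute value. By Claim~\ref{clm:moments} and Doob's inequality, the left-hand side of~\eqref{eq:error} tends to $0$ in probability, uniformly for $s,t$ in compact subsets of $(0,\infty)$.

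Enumerate the positive rationals. We can choose integers $j_n\to\infty$ slowly enough that $2^{j_n}\le t_n$ and the following event has probability tending to $1$.
\begin{enumerate}
\item[(a)] The left-hand side of~\eqref{eq:error} is at most $1/j_n$ in absolute value, for the first $j_n$ rationals $p$ and all $s,t\in[2^{-j_n},2^{j_n}]$.
\end{enumerate}
For $A\ge1$, consider also the following events.
\begin{enumerate}
\item[(b)] $\hat M_{-1}(2^{-j})\le A\,8^j$ for all $j\ge1$.
\item[(c)] $\hat R(2^{-j})\le A\,2^{-j/4}$ for all $1\le j\le j_n$.
\end{enumerate}
By Claim~\ref{clm:moments} and Markov's inequality, (b) fails with probability at most $9/A$. Likewise, $\Prob(\tau\le t_n)\le(1+32\sqrt{t_n})/\sqrt n\to0$, and so (c) fails with probability at most $o(1)+33A^{-1}\sum_{j\ge1}2^{-j/4}$.

Let $d$ be a metric for the convergence of states, and suppose that the theorem is false. Then there is $\eta>0$ such that, for infinitely many $n$, the event
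\[
d\big(\hat\nu_1,\mathrm{Law}(Y_2)\big)+\big|\hat N(1)-\tfrac12\big|>\eta
\]
has probability at least $\eta$. If $A$ is large, this event intersects the event that (a), (b) and (c) all hold, for infinitely many $n$. For each such $n$, pick one trajectory in the intersection.

By (a) and (b), this deterministic sequence satisfies the hypotheses of Lemma~\ref{lem:compact}. Let $(\nu_t)$ be a limit. By (c) and Claim~\ref{clm:ratio}, for all $j$ and $h$,
\[
\tfrac12\ge\sigma_{\nu_{2^{-j}}}(h)\ge\tfrac12-A\,2^{-j/4}\sqrt{3h}.
\]
So the limit has slope $\frac12$. By Theorem~\ref{thm:LK} and Corollary~\ref{cor:ss}, $\nu_1$ is the law of $Y_2$ and $N(1)=\frac12$. This contradicts the choice of the trajectories.
\end{proof}

It remains to prove the two claims.

\begin{proof}[Proof of Claim~\ref{clm:ratio}]
Write $u(p)=pM_3/M_2$. Elementary bounds on the exponential give
\[
V(p)\le pM_2,\qquad V'(p)\ge M_2(1-u),\qquad H(p)\ge\tfrac12p^2M_2(1-u/3).
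\]
If $u\le1$, it follows that $HV'/V^2\ge\frac12-u$ and $H(p)\ge p^2M_2/3$. Let $p_1=\sqrt{3h/M_2}$, so that $u(p_1)=R\sqrt{3h}$. If $u(p_1)>1$, there is nothing to prove. Otherwise $H(p_1)\ge h$, so $H^{-1}(h)\le p_1$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:moments}]
By~\eqref{eq:drift}, $N$ has drift $-M_{-1}+N/n\le-N(N-1/n)$. By Jensen's inequality, $v=\E N-1/n\ge0$ satisfies $v'\le-v^2$. Thus $\E N(t)\le1/t+1/n$ for all $t>0$, which gives the first bound. Since $M_{-1}$ is non-increasing, for $t\le n$ we have
\[
\frac t2\,\E M_{-1}(t)\le\Big(1+\frac t{2n}\Big)\E N(t/2)\le\frac9{2t},
\]
which is the second bound.

By~\eqref{eq:drift}, the drifts of $M_2$ and $M_3$ are
\[
2\Big(N-\frac1n\Big)M_2\qquad\text{and}\qquad\Big(3N-\frac6n\Big)M_3+3M_2 .
\]
By~\eqref{eq:qv}, the quadratic variation of $M_2$ grows at rate at most $4M_3/n$. Consider a jump which increases $M_2$ by $d_2\ge0$ and $M_3$ by $d_3\ge0$. Since $(1+u)^{-3/2}\le1-\frac32u+\frac{15}8u^2$ for $u\ge0$, it increases $R$ by at most
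\[
R\Big(-\frac32\frac{d_2}{M_2}+\frac{15}8\frac{d_2^2}{M_2^2}\Big)+\frac{d_3}{M_2^{3/2}} .
\]
When we sum over the jumps, the terms in $NR$ cancel. The drift of $R$ is therefore at most
\[
-\frac{3R}n+\frac{15}2\,\frac{R^2}{n\sqrt{M_2}}+\frac3{\sqrt{M_2}}\le\Big(3+\frac{8R^2}n\Big)\sqrt N,
\]
where we used $1=M_1^2\le NM_2$. Before time $\tau$, this is at most $11\sqrt N$. As $R(0)=1$, we conclude that
\[
\E R(t\wedge\tau)\le1+11\int_0^t\sqrt{2/s}\,\dd s\le1+32\sqrt t.\qedhere
\]
\end{proof}

\appendix
\section{General results used in the proofs}\label{app}

A \emph{Bernstein function} is a function $B(p)=\gamma+ap+\int_{(0,\infty)}(1-e^{-px})\,\mu(\dd x)$ on $(0,\infty)$, where $\gamma,a\ge0$ and $\int(1\wedge x)\,\mu(\dd x)<\infty$. Mechanisms are exactly the primitives, vanishing at $0$, of non-zero Bernstein functions.

\begin{lemma}[{\cite[Chapter~3]{SSV}}]\label{lem:bernstein}
The triple $(\gamma,a,\mu)$ is determined by $B$. A composition of Bernstein functions is a Bernstein function. If Bernstein functions converge pointwise on $(0,\infty)$ to a finite limit, then the limit is a Bernstein function, and the functions and all their derivatives converge locally uniformly on $(0,\infty)$.
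\end{lemma}

A positive measurable function $F$ \emph{varies regularly} with index $\rho$ at $0$, or at $\infty$, if $F(\lambda x)/F(x)\to\lambda^\rho$ there for every $\lambda>0$.

\begin{lemma}[{\cite[Sections~1.3, 1.5 and~1.7]{BGT}}]\label{lem:RV}
The following hold.
\begin{enumerate}
\item Let $L$ be the distribution function of a measure on $[0,\infty)$ with finite Laplace transform $\hat L$, and let $\rho\ge0$. Then $L$ varies regularly at $\infty$ with index $\rho$ if and only if $\hat L$ varies regularly at $0$ with index $-\rho$. In that case $\hat L(1/x)\sim\Gamma(1+\rho)L(x)$. If, moreover, $\rho>0$ and $L$ has a monotone density $\ell$, then $\ell(x)\sim\rho L(x)/x$.
\item If $F$ is continuous and varies regularly at $0$ with index $\rho>-1$, then $\int_0^pF\sim pF(p)/(1+\rho)$ as $p\to0$.
\item If $F$ is positive and continuously differentiable, and $pF'(p)/F(p)\to\rho$ as $p\to0$, then $F$ varies regularly at $0$ with index $\rho$.
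\item Let $F$ be continuous, strictly increasing and regularly varying at $0$ with index $\rho>0$. Then $F^{-1}$ has index $1/\rho$. If $G$ has index $\rho'$ at $0$, then $G\circ F$ has index $\rho\rho'$.
\end{enumerate}
\end{lemma}

\begin{lemma}[{\cite[Section~2]{BC}}]\label{lem:BC}
Let $K$ be a non-negative symmetric kernel on $\N^2$ with $K(i,j)\le A(i+j)$ for some constant $A$. For every non-negative $c(0)$ with $\sum_jjc_j(0)<\infty$, the discrete Smoluchowski equation has a non-negative solution on $[0,\infty)$, with each $c_j$ continuous and $\sum_jjc_j(t)$ constant.
\end{lemma}

For $K=K_b$ and unit mass, such a solution satisfies Definition~\ref{def:sol} and starts from its initial condition. Indeed, $M_{-1}\le1$, so the equations for the $c_j$ can be summed against any bounded $f$.

\end{document}
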